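\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title{Termination up to flops for klt fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that klt flips in dimension four terminate even when arbitrary crepant birational maps are inserted between them, also for NQC generalised pairs with real coefficients. This follows from a stabilisation theorem for divisors of log discrepancy at most two, which holds in every dimension.
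\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The first aim of this paper is to show that, in dimension four, the termination of klt flips does not depend on the flips being consecutive.

We work with projective generalised pairs, or g-pairs; usual pairs are those with zero nef part. A \emph{$K$-decreasing chain} is a sequence of birational maps
\begin{equation}\label{eq:chain}
(X_1,B_1+M_1)\overset{\pi_1}{\dashrightarrow}(X_2,B_2+M_2)\overset{\pi_2}{\dashrightarrow}(X_3,B_3+M_3)\overset{\pi_3}{\dashrightarrow}\cdots
\end{equation}
between g-pairs with the same nef part, such that no log discrepancy decreases at any step. In other words, the chain descends in the $K$-order of \cite{Kaw02}. The steps may be flips, divisorial contractions, flops, crepant extractions or any other crepant maps, in any order. Flips and divisorial contractions are examples of \emph{non-crepant quasi-flips}, see Definition \ref{dfn:qflip}.

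\begin{thm}\label{thm:main}
Consider a $K$-decreasing chain \eqref{eq:chain} of projective NQC klt g-pairs of dimension at most $4$, such that the coefficients of all $B_i$ lie in one set satisfying the descending chain condition.

Then only finitely many $\pi_i$ are non-crepant quasi-flips. In particular, only finitely many $\pi_i$ are flips or divisorial contractions.
\end{thm}

We call this \emph{termination up to flops}. Sequences of fourfold flips alone have a long history. Terminal and canonical flips were treated in \cite{KMM87,Fuj04}, and large classes of klt and log canonical flips in \cite{AHK07,Bir07,Mor18,CT23}. Termination for all log canonical fourfolds with rational boundary, and for g-pairs with rational data, was obtained in \cite{OAI26a,OAI26b}, and for usual pairs with real boundary in \cite{Liu26}. Fivefold g-pairs with rational data which are uniruled but not rationally connected are treated in \cite{Tra26}, where recent work of J.\ Liu on fivefold flips is also mentioned. In arbitrary dimension, termination is known for klt pairs with big boundary \cite{Has26}, and by \cite{Sho04,Lan26} it would follow in general from the ACC for minimal log discrepancies. The statements of these results concern sequences in which every step is negative. The results are not used here.

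The second aim is the following theorem, from which Theorem \ref{thm:main} is deduced. It has no hypothesis on the dimension or on the coefficients, and the g-pairs need not be NQC. We write $A_i(E)$ for the log discrepancy of a divisor $E$ with respect to $(X_i,B_i+M_i)$.

\begin{thm}\label{thm:stable}
Consider a $K$-decreasing chain \eqref{eq:chain} of projective klt g-pairs of any dimension, and fix a real number $c\leq2$. Then the sets
\[ \{E\mid A_i(E)<c\}\quad\text{and}\quad\{E\mid A_i(E)\leq c\} \]
do not depend on $i$ for $i\gg0$.
\end{thm}

It follows that, for NQC chains as in Theorem \ref{thm:main} but of any dimension, all but finitely many flips are isomorphisms in codimension two; see Theorem \ref{thm:codim}. We also obtain two results which reach dimension five. The second one verifies the hypothesis of the special termination theorem of Lazi\'c, Moraga and Tsakanikas \cite[Theorem 1.2]{LMT23} for projective fivefolds, with real boundary and real nef part.

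\begin{cor}\label{cor:gorenstein}
A $K$-decreasing chain of projective canonical Gorenstein fivefolds contains only finitely many non-crepant quasi-flips.
\end{cor}

\begin{cor}\label{cor:lc}
Every sequence of flips of a projective NQC log canonical g-pair of dimension $4$ terminates. In every sequence of flips of a projective NQC log canonical g-pair of dimension $5$, the flipping locus is eventually disjoint from the non-klt locus.
\end{cor}

These results fall short of the termination conjecture, and they do not settle it in a new dimension for usual pairs. What they add to the work cited above is the freedom to insert arbitrary $K$-decreasing maps between the flips, the real nef part, and Theorem \ref{thm:stable}. We do not know whether Theorem \ref{thm:stable} holds for $c>2$.

Counting divisors of small discrepancy is Shokurov's method of difficulty \cite{Sho85}. The use of cycles of codimension two goes back to \cite{KMM87}, and the treatment of the infinite families of divisors along the boundary, called echoes, to \cite{Fuj04,AHK07}; a refinement of the difficulty of \cite{AHK07} also underlies \cite{OAI26b}. Here we do not follow a difficulty step by step. Instead, we compare the first and the $i$-th model directly on a common open subset. The discrepancy between the two counts is bounded by the weight four part of a local cohomology group of degree three. This part has two sources. One is the second cohomology of the complement of the boundary, which is the same on all models. The other is the local class groups in codimension three, and each unit of their rank supplies one more divisor of log discrepancy at most two. This is Proposition \ref{pro:weight}. No property of the maps $\pi_i$ enters, other than the inequality of log discrepancies.

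\section{Preliminaries}\label{sec:prelim}

We work over $\C$. A \emph{divisor over $X$} is a prime divisor $E$ on a normal birational model of $X$, identified with its valuation $\ord_E$; its centre on $X$ is $c_X(E)$. An open subset is \emph{big} if its complement has codimension at least two. For singularities of pairs we refer to \cite{KM98}.

\subsection{Generalised pairs}

Following \cite{BZ16}, a projective \emph{g-pair} $(X,B+M)$ consists of a normal projective variety $X$, an effective $\R$-divisor $B$, a projective birational morphism $g\colon X'\to X$ and a nef $\R$-Cartier divisor $M'$ on $X'$, such that $M=g_*M'$ and $K_X+B+M$ is $\R$-Cartier. We call $M'$ the \emph{nef part}, and we identify it with its pullbacks to higher models. The g-pair is \emph{NQC} if $M'=\sum\mu_kM_k'$, where $\mu_k>0$ and the $M'_k$ are nef Cartier divisors.

Write $K_{X'}+B'+M'=g^*(K_X+B+M)$. The \emph{log discrepancy} of a prime divisor $E$ on $X'$ is
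\[ A(E,X,B+M):=1-\mult_EB'. \]
The g-pair is \emph{klt} if all log discrepancies are positive; they are then bounded below by a positive constant. A birational map of g-pairs with the same nef part is \emph{crepant} if it preserves all log discrepancies.

If $X$ is $\Q$-factorial, then $g^*M-M'\geq0$ by the Negativity lemma \cite[Lemma 3.39]{KM98}, and hence
\begin{equation}\label{eq:basic}
A(E,X,B+M)\leq A(E,X,0)-\ord_EB.
\end{equation}
We say that the nef part \emph{descends} over an open subset $U\subseteq X$ if $g^*M=M'$ over $U$. This holds over some big open subset, and it gives equality in \eqref{eq:basic} whenever $c_X(E)$ meets $U$.

\subsection{Terminal models}

\begin{dfn}
A projective klt g-pair $(Y,\Delta+N)$ is \emph{terminal} if $Y$ is $\Q$-factorial and $A(E,Y,\Delta+N)>1$ for every exceptional divisor $E$ over $Y$. An open subset $U\subseteq Y$ is \emph{good} if it is big, if $U$ and $U\cap\Supp\Delta$ are smooth, and if the nef part descends over $U$.
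\end{dfn}

By \eqref{eq:basic}, such a variety $Y$ has terminal singularities, so $\codim\Sing Y\geq3$. In particular, good open subsets exist. Blowing up a subvariety $C$ of codimension two and using \eqref{eq:basic} again, we get
\begin{equation}\label{eq:mult}
\mult_C\Delta<1.
\end{equation}

A klt g-pair has finitely many exceptional divisors of log discrepancy at most $1$, by \cite[Proposition 2.36(2)]{KM98} applied on a log resolution carrying the nef part. By \cite[Lemma 4.5]{BZ16}, there is a crepant $\Q$-factorial model extracting any given set of these divisors and no others. Extracting all of them gives a terminal g-pair $(Y,\Delta+N)$, which we call a \emph{terminal model}. The prime divisors on $Y$ are exactly the divisors of log discrepancy at most $1$.

Let $C$ be a subvariety of codimension two which lies in a prime divisor $D$, and assume that $Y$ and $D$ are smooth at the generic point of $C$. Choose coordinates $x,y$ there with $D=\{x=0\}$. The \emph{$k$-th echo} of $D$ along $C$ is the monomial divisor $E$ with $\ord_Ex=k$ and $\ord_Ey=1$. It satisfies $A(E,Y,0)=k+1$. The last part of the next lemma is taken from \cite[\S1]{AHK07}.

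\begin{lem}\label{lem:echo}
Let $(Y,\Delta+N)$ be a terminal g-pair, with log discrepancy function $A$.
\begin{enumerate}[(i)]
\item If $T\subseteq Y$ is a closed subset of codimension at least two, then only finitely many divisors $E$ satisfy $c_Y(E)\subseteq T$ and $A(E)\leq2$.
\item Let $U$ be a good open subset, and let $E$ be an exceptional divisor with $A(E)\leq2$ whose centre $C$ meets $U$. Then $\codim C=2$. If $C\nsubseteq\Supp\Delta$, then $E$ is the blowup of $C$ and $A(E)=2$. If $C$ lies in a component $D$ of $\Delta$ with coefficient $b$, then $E$ is the $k$-th echo of $D$ along $C$ for some $k\geq1$, and $A(E)=1+k(1-b)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take a log resolution $W\to Y$ which carries the nef part and on which the preimage of $T$ is a divisor. Let $F=\sum F_l$ be the reduced sum of the exceptional divisors and of the strict transform of $\Delta$. Then
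\[ A(E)=A(E,W,F)+\sum A(F_l)\ord_EF_l. \]
The centre of $E$ lies in an exceptional $F_l$, so the sum exceeds $1$. Hence the non-negative integer $A(E,W,F)$ is zero, and $E$ is monomial for $(W,F)$. Its weights are bounded since all $A(F_l)$ are positive.

For (ii), if $C\nsubseteq\Supp\Delta$, then $A(E)=A(E,Y,0)$ and the assertion is standard. Otherwise
\[ A(E)=A(E,Y,D)+(1-b)\ord_ED, \]
where $A(E,Y,D)$ is a positive integer, which must then be $1$. Choose coordinates $x,y_1,\dots,y_r$ at the generic point of $C$ with $D=\{x=0\}$. The log discrepancy of $E$ with respect to $\{xy_1\cdots y_r=0\}$ is $1-\sum\ord_Ey_l$, and it is non-negative. Thus $r=1$, $\ord_Ey_1=1$ and $E$ is monomial.
\end{proof}

\subsection{Quasi-flips}

The following is a slightly more permissive version of Shokurov's notion from \cite{Sho04}.

\begin{dfn}\label{dfn:qflip}
Let $\pi\colon(X,B+M)\dashrightarrow(X^+,B^++M^+)$ be a birational map of projective g-pairs with the same nef part, which decreases no log discrepancy. It is a \emph{quasi-flip} if $\pi=(\theta^+)^{-1}\circ\theta$ for birational morphisms $\theta\colon X\to Z$ and $\theta^+\colon X^+\to Z$ onto a normal projective variety, such that ${-}(K_X+B+M)$ and $K_{X^+}+B^++M^+$ are nef over $Z$.
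\end{dfn}

Flips and divisorial contractions are non-crepant quasi-flips by \cite[Lemma 2.8(iii)]{LMT23}. So is the identity map, if it lowers a coefficient of the boundary. This is why Theorem \ref{thm:main} needs a condition on the coefficients.

Part (ii) below is a version of \cite[Lemma 5-1-17]{KMM87}.

\begin{lem}\label{lem:qflip}
Let $\pi$ be a non-crepant quasi-flip in dimension $n$, and let $A$ and $A^+$ be the log discrepancy functions of its source and its target. Then there is a non-empty closed subset $T\subsetneq Z$ such that:
\begin{enumerate}[(i)]
\item $A(E)<A^+(E)$ if and only if $c_Z(E)\subseteq T$;
\item $\codim\theta^{-1}(T)+\codim(\theta^+)^{-1}(T)\leq n+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G$ be the normalisation of the graph of $\pi$, with morphisms $p$, $q$ and $h$ to $X$, $X^+$ and $Z$. With compatible choices of canonical divisors, set
\[ P:=p^*(K_X+B+M)-q^*(K_{X^+}+B^++M^+). \]
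Then $\ord_EP=A^+(E)-A(E)$ for every $E$. Hence $P$ is a non-zero effective $\R$-Cartier divisor, and ${-}P$ is nef over $Z$. By \cite[Lemma 3.39(2)]{KM98} we have $\Supp P=h^{-1}(T)$ for $T:=h(\Supp P)$, which gives (i). A component $D$ of $P$ is finite over $p(D)\times q(D)$. Therefore $\dim p(D)+\dim q(D)\geq n-1$, which gives (ii).
\end{proof}

\subsection{Divisors over points of codimension two}

\begin{lem}\label{lem:grid}
Fix a finite set $I\subseteq(0,1)$, positive real numbers $\mu_1,\dots,\mu_s$ and $\varepsilon\in(0,1]$. There is a finite set $\Gamma\subseteq(0,2]$ with the following property.

Let $(X,B+M)$ be a g-pair whose log discrepancies are at least $\varepsilon$, such that the coefficients of $B$ lie in $I$ and the nef part is $\sum\mu_kM_k'$ with $M'_k$ nef and Cartier. Then every subvariety $C\subseteq X$ of codimension one or two is the centre of a divisor $E$ with $A(E,X,B+M)\in\Gamma$.
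\end{lem}

\begin{proof}
Let $\Sigma$ be the additive monoid generated by $I$ and the $\mu_k$, and set
\[ \Gamma:=\Big\{\frac{d-\sigma}{e}\ \Big|\ d\in\{1,2\},\ \sigma\in\Sigma,\ \sigma<d,\ e\in\Z,\ 1\leq e\leq2/\varepsilon\Big\}. \]
If $\codim C=1$, take $E=C$.

Assume $\codim C=2$. A small $\Q$-factorial model is an isomorphism over the generic point of $C$, so $X$ is klt there by \eqref{eq:basic}. Klt surface singularities are quotient singularities \cite[Proposition 4.18]{KM98}. Hence there are a smooth variety $\widetilde X$, a quasi-finite morphism $\widetilde X\to X$ which is \'etale in codimension one, and a subvariety $\widetilde C\subseteq\widetilde X$ dominating $C$. Pull the g-pair back to $\widetilde X$, and let $\widetilde E$ be the blowup of $\widetilde C$.

Let $\widetilde M'_k$ be the pullback of $M_k'$ to a high model $\widetilde g\colon\widetilde X'\to\widetilde X$. The divisor $\widetilde g^*\widetilde g_*\widetilde M_k'-\widetilde M'_k$ is Cartier since $\widetilde X$ is smooth, and it is effective by the Negativity lemma. Thus the log discrepancy of $\widetilde E$ is $2-\sigma$ for some $\sigma\in\Sigma$. The valuation $\ord_{\widetilde E}$ restricts to $e\cdot\ord_E$, where $E$ is a divisor over $X$ with centre $C$ and $e$ is a positive integer. By the ramification formula, as in \cite[Proposition 5.20]{KM98}, we have $2-\sigma=e\cdot A(E,X,B+M)\geq e\varepsilon$.
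\end{proof}

\section{Cohomology of the smooth locus}

In this section $Y$ is a $\Q$-factorial projective variety with terminal singularities, $j\colon V\to Y$ is the inclusion of its smooth locus, and $S\subseteq Y$ is either a reduced divisor or $Y$ itself. Cohomology has rational coefficients, unless stated otherwise, and it carries Deligne's mixed Hodge structure \cite{Del74}.

\begin{notation}
For an open subset $U\subseteq V$, we write $H^k_S(U)$ for cohomology with supports in $S\cap U$, and we set
\[ w(U,S):=\dim\Gr^W_4H^3_S(U). \]
If $U$ is big, then $m(Y,U,S)$ denotes the number of irreducible components of $Y\setminus U$ which have codimension two and lie in $S$.
\end{notation}

We often use that $H^k_T(V)=0$ for $k<2\codim T$.

\begin{lem}\label{lem:count}
For every big open subset $U\subseteq V$ we have
\[ w(U,S)-w(V,S)\leq m(Y,U,S)\leq w(U,S)+\dim H^4_S(V). \]
\end{lem}

\begin{proof}
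Set $T:=(S\cap V)\setminus U$. By excision, there is an exact sequence of mixed Hodge structures
\[ H^3_S(V)\to H^3_S(U)\to H^4_T(V)\to H^4_S(V). \]
Since $\codim\Sing Y\geq3$, the group $H^4_T(V)$ is a sum of $m(Y,U,S)$ copies of $\Q(-2)$. Apply the exact functor $\Gr^W_4$.
\end{proof}

The rest of the section bounds $w(V,S)$ from above.

\begin{lem}\label{lem:normal}
If $S$ is a divisor which is regular in codimension one, then $w(V,S)=0$.
\end{lem}

\begin{proof}
Let $S^\circ$ be the smooth locus of $S\cap V$. Its complement in $S$ has codimension at least three in $Y$, so $H^3_S(V)\simeq H^1(S^\circ)(-1)$. Moreover, $S^\circ$ is big in the normalisation $S^\nu$. Choose a resolution $\widetilde S\to S^\nu$ such that $\widetilde S\setminus S^\circ$ is a simple normal crossings divisor; this divisor is exceptional. Then $\Gr^W_2H^1(S^\circ)$ is the space of linear relations among the classes of its components in $H^2(\widetilde S)$. There are none, by the Negativity lemma.
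\end{proof}

\begin{dfn}
A divisor $E$ over $Y$ is \emph{special} if its centre is a component of $\Sing Y$ of codimension three, if $A(E,Y,0)=2$, and if $\ord_ED\geq1$ for every prime divisor $D\subseteq Y$ containing $c_Y(E)$.
\end{dfn}

Fix a Whitney stratification of $Y$ for which $\Sing Y$ is a union of strata. For a component $Q$ of $\Sing Y$ of codimension three, let $Q^\circ\subseteq Q$ be the open stratum, and let $L_Q$ be the link of a normal slice. This slice is an isolated threefold singularity, so $L_Q$ is a closed oriented $5$-manifold. The sheaf
\[ \mathcal H^k_Q:=(R^kj_*\Q)|_{Q^\circ} \]
is a local system with stalk $H^k(L_Q)$.

\begin{lem}\label{lem:local}
There are at least $\dim H^0(Q^\circ,\mathcal H^3_Q)$ special divisors with centre $Q$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $R=\OO_{Y,Q}$, with henselisation $R^h$ and strict henselisation $R^{sh}$. We first show that $\rho:=\dim H^0(Q^\circ,\mathcal H^3_Q)$ is the rank of $\Cl(R^h)$.

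Lift a transcendence basis of $\C(Q)$ to $R$. It generates a field whose algebraic closure is isomorphic to $\C$. Hence $R^{sh}$ is isomorphic to the henselisation of an isolated complex terminal threefold singularity. This singularity is rational, so its analytic class group is the integral second cohomology of its link by \cite[Satz 6.1]{Fle81}. As the singularity is isolated, its analytic and henselian class groups agree by \cite{Elk73}. Thus $\Cl(R^{sh})$ is finitely generated, and the Kummer map
\[ \Cl(R^{sh})\otimes\Q_\ell\to H^2_{\text{\'et}}\big(\Spec R^{sh}\setminus\{\mathfrak m\},\Q_\ell(1)\big) \]
is an isomorphism. It is equivariant for the absolute Galois group of $\C(Q)$, and its target is the geometric generic stalk of the $\ell$-adic version of $\mathcal H^2_Q$.

The Galois group acts on $\Cl(R^{sh})$ through a finite quotient, and by taking norms we see that the invariants in $\Cl(R^{sh})\otimes\Q$ are $\Cl(R^h)\otimes\Q$. Therefore $\mathcal H^2_Q$ has finite monodromy, and $\dim H^0(Q^\circ,\mathcal H^2_Q)$ is the rank of $\Cl(R^h)$. By Poincar\'e duality on $L_Q$, the local system $\mathcal H^3_Q$ is dual to $\mathcal H^2_Q$. A representation of a finite group and its dual have invariants of the same dimension, and the claim follows.

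\medskip

\emph{Step 2.} Choose Weil divisors $D_1,\dots,D_\rho$ which are independent in $\Cl(R^h)\otimes\Q$. They are defined on an \'etale neighbourhood $Y'\to Y$ of the generic point of $Q$ with trivial residue field extension. Let $Q'\subseteq Y'$ be the corresponding subvariety; we may assume that $\Sing Y'=Q'$. Let $g\colon\widehat Y\to Y'$ be a small $\Q$-factorialisation \cite[Corollary 1.4.3]{BCHM10}. Its fibre over the generic point of $Q'$ has dimension at most one. Let $C_1,\dots,C_t$ be the irreducible curves in this fibre.

Assume that a $\Q$-linear combination $D$ of the $D_l$ has a strict transform of degree zero on every $C_a$. After shrinking $Y'$, this strict transform is numerically trivial over $Y'$, and so is $K_{\widehat Y}$. By the basepoint free theorem, $D$ is then $\Q$-Cartier, so $D=0$ in $\Cl(R^h)\otimes\Q$. It follows that $t\geq\rho$.

The closure of $C_a$ has codimension two in the terminal variety $\widehat Y$, which is thus smooth at its generic point. Its blowup $E_a$ has centre $Q'$ and log discrepancy $2$. Let $D\subseteq Y$ be a prime divisor containing $Q$. It is $\Q$-Cartier, and its pullback to $\widehat Y$ contains $C_a$. This pullback is an integral divisor since $g$ is small. Hence $\ord_{E_a}D\geq1$.

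Finally, for any resolution $W\to Y$, the \'etale morphism $W\times_YY'\to W$ identifies the fibres over the generic points of $Q'$ and $Q$. Therefore the $E_a$ restrict to $t$ distinct divisors over $Y$ with the same log discrepancies and the same orders along divisors of $Y$. They are special.
\end{proof}

\begin{pro}\label{pro:weight}
We have
\[ w(V,S)\leq\dim H^2(V\setminus S)+\#\{E\text{ special}\mid c_Y(E)\subseteq S\}. \]
\end{pro}

\begin{proof}
Consider the restriction map
\[ r=(r_Q)\colon H^3(V)\to\bigoplus_QH^0(Q^\circ,\mathcal H^3_Q), \]
where $Q$ runs over the components of $\Sing Y$ of codimension three. We claim that
\begin{equation}\label{eq:kernel}
\ker r\subseteq W_3H^3(V).
\end{equation}
If $\dim Y\leq2$, then $V=Y$ and this is clear. Otherwise, let $Y_3\subseteq Y$ be a general linear section of dimension three in some projective embedding, and set $V_3:=Y_3\cap V$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[II.1.2]{GM88}, the map $H^3(V)\to H^3(V_3)$ is injective. The set $Y_3\setminus V_3$ consists of finitely many points $x$. Each of them lies on some $Q^\circ$, and there $Y_3$ is a normal slice, with link $L_x\simeq L_Q$. We have an exact sequence
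\[ H^3(Y_3)\to H^3(V_3)\to\bigoplus_xH^3(L_x). \]
Thus, if $r(\alpha)=0$, then $\alpha|_{V_3}$ comes from $H^3(Y_3)$. This group has weights at most $3$ since $Y_3$ is projective. Morphisms of mixed Hodge structures are strict for the weight filtration, and \eqref{eq:kernel} follows.

Now let $K$ be the kernel of $H^3(V)\to H^3(V\setminus S)$. There is an exact sequence
\[ H^2(V\setminus S)\to H^3_S(V)\to K\to0. \]
If $Q\nsubseteq S$, then a general point of $Q$ has a neighbourhood disjoint from $S$, so $r_Q$ vanishes on $K$. By \eqref{eq:kernel} we obtain
\[ \dim\Gr_4^WK\leq\dim K/W_3K\leq\dim r(K)\leq\sum_{Q\subseteq S}\dim H^0(Q^\circ,\mathcal H^3_Q), \]
and we conclude by Lemma \ref{lem:local}.
\end{proof}

\section{Stabilisation of divisors of small log discrepancy}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We may assume that $c>0$. Let $J$ be one of the intervals $(0,c)$ and $(0,c]$, and set
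\[ \mathcal S_i:=\{E\mid A_i(E)\in J\}. \]
These sets form a decreasing sequence. It suffices to show that, after discarding finitely many terms of the chain, the set $\mathcal S_1\setminus\mathcal S_i$ is finite and its cardinality is bounded independently of $i$.

\medskip

\emph{Step 1. Terminal models.} Let $(Y_i,\Delta_i+N_i)$ be a terminal model of $(X_i,B_i+M_i)$, and let $V_i$ be the smooth locus of $Y_i$. Since $A_i\leq A_{i+1}$, every prime divisor on $Y_{i+1}$ is a divisor on $Y_i$. The Picard number drops whenever a divisor is contracted. Hence we may assume that all $Y_i$ are isomorphic in codimension one, and we use the same name for a divisor and its strict transforms.

The coefficients of $\Delta_i$ do not increase with $i$. We may thus assume that
\[ \Delta_i=\sum_jb_{j,i}D_j\quad\text{with }0<b_{j,i}<1 \]
for a fixed finite set of prime divisors $D_j$. The coefficients $b_{j,i}$ need not stabilise. However, the non-negative integers
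\[ e_j:=\#\{k\geq1\mid1+k(1-b_{j,i})\in J\} \]
do not increase with $i$, so we may assume that they do not depend on $i$. Likewise, we may assume that the condition $D_j\in\mathcal S_i$ does not depend on $i$. Then $\mathcal S_1\setminus\mathcal S_i$ consists of exceptional divisors. Note that all $e_j$ are positive if $2\in J$.

On each $Y_i$ define closed subsets $S_1\supseteq S_2\supseteq\cdots$ by
\[ S_k:=\begin{cases}Y_i&\text{if }k=1\text{ and }2\in J,\\ \bigcup_{e_j\geq k}D_j&\text{otherwise.}\end{cases} \]
Only finitely many are non-empty, and all sums over $k$ below run over those. If $e_j\geq2$, then $b_{j,i}\geq1/2$. Hence, by \eqref{eq:mult}:
\begin{equation}\label{eq:R1}
\text{for }k\geq2\text{, the divisor }S_k\subseteq Y_i\text{ is regular in codimension one.}
\end{equation}

\medskip

\emph{Step 2. A common open subset.} Fix a good open subset $U_0\subseteq Y_1$, and let $n_0$ be the number of divisors in $\mathcal S_1$ whose centre lies in $Y_1\setminus U_0$. It is finite by Lemma \ref{lem:echo}(i).

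Now fix $i$, and choose a big open subset $U\subseteq U_0$ on which $Y_1\dashrightarrow Y_i$ is an open embedding. Then $U$ is good in both $Y_1$ and $Y_i$. By Lemma \ref{lem:echo}(ii), an exceptional divisor whose centre meets $U$ belongs to $\mathcal S_i$ precisely in two cases:
\begin{enumerate}[(a)]
\item it is the blowup of a subvariety of codimension two not contained in $\bigcup D_j$, and $2\in J$;
\item it is a $k$-th echo of some $D_j$, and $k\leq e_j$.
\end{enumerate}
The same description applies to $\mathcal S_1$. For $l\in\{1,i\}$, let $n_l$ be the number of divisors in $\mathcal S_l$ whose centre on $Y_l$ does not meet $U$. These numbers are finite by Lemma \ref{lem:echo}(i), and
\begin{equation}\label{eq:difference}
\#(\mathcal S_1\setminus\mathcal S_i)=n_1-n_i.
\end{equation}

\medskip

\emph{Step 3. An upper bound for $n_1$.} Consider a divisor counted by $n_1$ but not by $n_0$. Its centre $C$ meets $U_0$, so it has codimension two by Lemma \ref{lem:echo}(ii), and it is a component of $Y_1\setminus U$. The description in (a) and (b) is valid on $U_0$, and it shows that exactly $\#\{k\mid C\subseteq S_k\}$ divisors in $\mathcal S_1$ have centre $C$. Together with Lemma \ref{lem:count}, this gives
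\begin{equation}\label{eq:upper}
n_1\leq n_0+\sum_km(Y_1,U,S_k)\leq n_0+\sum_k\big(w(U,S_k)+\dim H^4_{S_k}(V_1)\big).
\end{equation}

\medskip

\emph{Step 4. A lower bound for $n_i$.} Let $C$ be a component of $Y_i\setminus U$ of codimension two, and set $e:=\#\{k\mid C\subseteq S_k\}$. We claim that at least $e$ divisors in $\mathcal S_i$ have centre $C$.

Assume that $e=1$, and let $E$ be the blowup of $C$. If $2\in J$, then $A_i(E)\leq2$ by \eqref{eq:basic}. If $2\notin J$, then $C\subseteq D_j$ for some $j$ with $e_j\geq1$, and $A_i(E)\leq1+(1-b_{j,i})$. In both cases $E\in\mathcal S_i$.

Assume that $e\geq2$. Then $C\subseteq D_j$ for some $j$ with $e_j=e$, and $D_j$ is smooth at the generic point of $C$ by \eqref{eq:R1}. By \eqref{eq:basic}, the $k$-th echo of $D_j$ along $C$ has log discrepancy at most $1+k(1-b_{j,i})$. Hence the first $e$ echoes belong to $\mathcal S_i$, and the claim is proved.

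Next, let $s_i$ be the number of special divisors over $Y_i$ whose centre lies in $S_1$. The two estimates in the case $e=1$ apply to each of them without change, so they all belong to $\mathcal S_i$. Their centres have codimension three and do not meet $U$. Therefore
\[ n_i\geq s_i+\sum_km(Y_i,U,S_k)\geq s_i+\sum_k\big(w(U,S_k)-w(V_i,S_k)\big), \]
where the second inequality is Lemma \ref{lem:count}.

For $k\geq2$ we have $w(V_i,S_k)=0$ by \eqref{eq:R1} and Lemma \ref{lem:normal}. For $k=1$, Proposition \ref{pro:weight} gives
\[ w(V_i,S_1)\leq\dim H^2(V_i\setminus S_1)+s_i. \]
The second cohomology of a smooth variety does not change when a closed subset of codimension at least two is removed, so
\[ H^2(V_i\setminus S_1)\simeq H^2(U\setminus S_1)\simeq H^2(V_1\setminus S_1). \]
Consequently,
\begin{equation}\label{eq:lower}
n_i\geq\sum_kw(U,S_k)-\dim H^2(V_1\setminus S_1).
\end{equation}

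\medskip

\emph{Step 5. Conclusion.} The numbers $w(U,S_k)$ depend only on the pairs $(U,S_k\cap U)$, so they are the same in \eqref{eq:upper} and in \eqref{eq:lower}. By \eqref{eq:difference} we obtain
\[ \#(\mathcal S_1\setminus\mathcal S_i)\leq n_0+\dim H^2(V_1\setminus S_1)+\sum_k\dim H^4_{S_k}(V_1). \]
The right hand side does not depend on $i$.
\end{proof}

\section{Termination}

\begin{thm}\label{thm:codim}
Consider a $K$-decreasing chain \eqref{eq:chain} of projective NQC klt g-pairs of any dimension, such that the coefficients of all $B_i$ lie in one set satisfying the descending chain condition.

Then there is an integer $i_0$ with the following property. If $i\geq i_0$ and $\pi_i$ is a quasi-flip, then every divisor $E$ with $A_i(E)<A_{i+1}(E)$ has centre of codimension at least three on both $X_i$ and $X_{i+1}$. In particular, if $\pi_i$ is a flip, then its flipping and flipped loci have codimension at least three.
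\end{thm}

\begin{proof}
Every component $D$ of every $B_i$ satisfies $A_1(D)<1$, and there are finitely many such divisors. The coefficient of $D$, at the indices where $D$ appears in the boundary, does not increase with $i$. By the descending chain condition it takes finitely many values. Thus the coefficients of all $B_i$ lie in a finite set $I$. Moreover, $A_i\geq A_1\geq\varepsilon$ for some $\varepsilon\in(0,1]$, and the nef part is fixed. Lemma \ref{lem:grid} therefore gives one finite set $\Gamma\subseteq(0,2]$ for all terms of the chain. By Theorem \ref{thm:stable}, there is $i_0$ such that the sets $\{A_i<\gamma\}$ and $\{A_i\leq\gamma\}$ are constant for $i\geq i_0$, for all $\gamma\in\Gamma$.

Let $\pi_i$ be a quasi-flip with $i\geq i_0$, and let $E$ be a divisor with $A_i(E)<A_{i+1}(E)$. Assume that $c_{X_i}(E)$ has codimension at most two. By Lemma \ref{lem:grid}, there is a divisor $F$ with the same centre on $X_i$ and with $\gamma:=A_i(F)\in\Gamma$. By Lemma \ref{lem:qflip}(i) we have $A_{i+1}(F)>\gamma$. Thus $\{A_i\leq\gamma\}\neq\{A_{i+1}\leq\gamma\}$, a contradiction.

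If $c_{X_{i+1}}(E)$ has codimension at most two, we find in the same way a divisor $F$ with $\gamma:=A_{i+1}(F)\in\Gamma$ and $A_i(F)<\gamma$. Thus $\{A_i<\gamma\}\neq\{A_{i+1}<\gamma\}$, again a contradiction.

The last assertion holds because a flip strictly increases the log discrepancy of every divisor whose centre lies in the flipping or in the flipped locus \cite[Lemma 2.8(iii)]{LMT23}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $i_0$ be as in Theorem \ref{thm:codim}, and assume that $\pi_i$ is a non-crepant quasi-flip for some $i\geq i_0$. Let $T$ be as in Lemma \ref{lem:qflip}. Every component of the preimage of $T$ in $X_i$ or in $X_{i+1}$ is the centre of some divisor, and the log discrepancy of this divisor increases by Lemma \ref{lem:qflip}(i). Hence both preimages have codimension at least three. Lemma \ref{lem:qflip}(ii) then gives $\dim X_i\geq5$, a contradiction.
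\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gorenstein}]
All log discrepancies in the chain are positive integers. By Theorem \ref{thm:stable}, the sets $\{A_i\leq1\}$ and $\{A_i\leq2\}$ are constant for $i\gg0$. Assume that $\pi_i$ is a non-crepant quasi-flip for some large $i$. As in the previous proof, both preimages of $T$ have codimension at least three, and hence exactly three by Lemma \ref{lem:qflip}(ii).

Minimal log discrepancies at points of codimension three are at most $3$ by \cite{Amb99}. Thus there is a divisor $E$ over $T$ with $A_{i+1}(E)\leq3$. By Lemma \ref{lem:qflip}(i) we have $A_i(E)<A_{i+1}(E)$, so $A_i(E)\in\{1,2\}$. Then $E$ leaves one of the two constant sets at the $i$-th step, a contradiction.
\end{proof}

It remains to pass to log canonical g-pairs.

\begin{proof}[Proof of Corollary \ref{cor:lc}]
A sequence of flips is a $K$-decreasing chain with fixed coefficients. By Theorem \ref{thm:main}, flips terminate for projective NQC $\Q$-factorial klt g-pairs of dimension at most $4$. We now apply two results of \cite{LMT23}, with the base $Z$ a point.

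By \cite[Lemma 5.2]{LMT23}, termination for NQC $\Q$-factorial klt g-pairs of dimension at most $d$ implies termination for NQC log canonical g-pairs of dimension $d$. With $d=4$, this is the first assertion.

By \cite[Theorem 1.2]{LMT23}, the same hypothesis with $d=n-1$ implies that, in any sequence of flips of an NQC log canonical g-pair of dimension $n$, the flipping locus eventually avoids the non-klt locus. The proof there applies the termination hypothesis to dlt blowups of log canonical centres, which are projective in our situation. It also uses the existence of minimal models for smooth varieties of dimension at most $n-1$, which for $n=5$ follows from \cite{KMM87} and the existence of flips \cite{BCHM10}. This gives the second assertion.
\end{proof}

\end{document}
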